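\documentclass[11pt]{article}
\usepackage[letterpaper,margin=0.90in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\opt}{\text{\sc opt}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\br}{\mathrm{br}}
\newcommand{\E}{\mathbb{E}}

\title{On the cost of approximate equilibria in undirected network design games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace*{-0.6in}
\begin{abstract}
We study the price of stability of approximate equilibria in network design games with fair cost sharing, on undirected graphs with arbitrary terminal pairs. We prove a bound that does not depend on the number of players. For every $0<\delta\le 1/2$ there is a profile that costs $O(\log(1/\delta))$ times the optimum, and in which the gains that the players could obtain by unilateral deviations add up to at most $\delta$ times the optimum. Such a profile can be found in randomized polynomial time. On directed graphs with $n$ players, the same requirement can force a cost of $\Omega(\log n)$ times the optimum. The profile minimizes a bounded variant of Rosenthal's potential. Its analysis rests on a rerouting lemma which shows that, in an undirected graph, a small random sample of the players' deviations can serve all of them.
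\end{abstract}

\section{Introduction}

A Nash equilibrium requires that no player can gain anything at all by changing her strategy. Much of algorithmic game theory works with relaxations that tolerate small gains, and these matter for efficiency as well as for computation. The price of stability (PoS), which compares the cheapest equilibrium with the optimum, can only decrease when more profiles count as stable. Christodoulou, Koutsoupias and Spirakis \cite{CKS} quantified this decrease for linear congestion games, where the PoS is a small constant to begin with.

The question is more pressing for network design with fair cost sharing, the class of congestion games studied by Anshelevich et al.\ \cite{ADK}. Each of $n$ players connects two terminals by a path, and the cost of an edge is split equally among its users. The PoS is at most the harmonic number $H_n$. For directed graphs this is tight, and tolerating small gains does not help. For undirected graphs with arbitrary terminal pairs, the known upper bounds also grow with $n$. Does a small tolerance remove the dependence on $n$ in the undirected case? We show that it does, when the tolerance applies to the sum of the players' possible gains.

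The usual candidate for a cheap equilibrium, a minimizer of Rosenthal's potential, cannot give such a bound \cite{KM}. We use a potential in which the contribution of an edge stays bounded as its load grows. Its minimizers are cheap, but they almost ignore what players pay on crowded edges. A player on a long crowded path may therefore be able to save most of her cost by opening a short private edge. In directed graphs this can happen to all players at once. In undirected graphs, we show that if it happens to many players, then a small sample of their shortcuts can serve all of them, and this lowers the potential.

\subsection{Our contribution and related work}

We start from the multiplicative definition of \cite{CKS}: a player is content if she pays at most $1+\epsilon$ times the cost of her best response. A profile is an \emph{$(\epsilon,\delta)$-equilibrium} if the amounts by which the players exceed this bound add up to at most $\delta\cdot\opt$. For $\delta=0$ these are the $\epsilon$-Nash equilibria of \cite{CKS}. For $\epsilon=0$ the sum is the total regret, that is, the gap function of Nikaid\^o and Isoda \cite{NI}. A similar two-parameter relaxation is used for selfish routing in \cite{FRV}.

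Our main result (Theorem~\ref{thm:main}) is that every undirected game has an $(\epsilon,\delta)$-equilibrium of cost
\[
\Big(1+\frac{O(\log(1/\delta))}{1+\epsilon}\Big)\opt .
\]
It holds already for $\epsilon=0$, and the hidden constant is absolute. Consequently, a network of cost $O(\opt)$ can be made exactly stable by side payments worth an arbitrarily small fixed fraction of $\opt$. The proof also yields an efficient algorithm. Table~\ref{tab:results} lists the bounds.

\begin{table}[htbp]
\centering
\renewcommand{\arraystretch}{1.7}
\begin{tabular}{|c||c|c|}
\hline
 & Undirected (Section~\ref{sec:pos}) & Directed (Section~\ref{sec:directed})\\
\hline\hline
$0<\delta<1/4$ & at most $1+\frac{O(\log(1/\delta))}{1+\epsilon}$ & at least $\frac{H_n}{4(1+\epsilon)}$\\
\hline
$\delta=0$ & at most $1+\frac{O(\log\log n)}{1+\epsilon}$ & at least $\frac{H_n}{4(1+\epsilon)}$\\
\hline
\end{tabular}
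\caption{The worst-case price of stability of $(\epsilon,\delta)$-equilibria. The upper left entry is the main result. The lower left entry is a by-product of its proof.}
\label{tab:results}
\end{table}

Earlier work on undirected games concerns mostly exact equilibria. For broadcast games, where all players share a sink and every vertex is a source, the PoS was reduced to a constant in a sequence of papers \cite{FKLOS,LL,BFM}. For multicast games, where only the sink is shared, Li \cite{Li} proved $O(\log n/\log\log n)$, and Freeman, Haney and Panigrahi \cite{FHP} proved a constant for quasi-bipartite graphs. For arbitrary pairs, the bound $H_n$ was improved to about $H_{n/2}$ \cite{DFKM,MMM}, and the best published lower bound is $348/155$ \cite{BCFM}. The closest work is the recent preprint \cite{RGR}. It shows that minimizers of Rosenthal's potential cost $O(\log\log n)\,\opt$ in multicast games and $O((\log\log n)^2)\,\opt$ for arbitrary pairs. Kawase and Makino \cite{KM} showed that these minimizers can cost $\Omega(\sqrt{\log\log n})\,\opt$. Stabilizing networks by subsidies is studied in \cite{ACFK}. We know of no earlier bound for arbitrary pairs that is independent of $n$ for small fixed $\epsilon$ and $\delta$.

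Several ideas are borrowed. Minimizing a modified potential to obtain an approximate equilibrium is the method of \cite{CKS}. Bounding the cost of a potential minimizer by rerouting players at random is the approach of \cite{RGR}, and building a network from a sample of the demands is standard in rent-or-buy problems \cite{GKPR}. The step in Lemma~\ref{lem:forest} that doubles a $3$-edge-connected graph is due to Jaeger \cite{Jae}. What we add is a rerouting lemma with no loss in terms of $n$, and its use to bound regret.

Two things are not proved here. First, the bound that is independent of $n$ needs $\delta>0$, so players who pay a small part of the total cost may be far from a best response. We leave open whether it holds for arbitrary pairs with $\delta=0$ and fixed $\epsilon>0$. Second, we give no undirected lower bound in terms of $\delta$.

\section{Definitions}

A \emph{network design game} consists of a graph $G=(V,E)$, edge costs $c_e\ge0$, and $n$ players. The graph is undirected except in Section~\ref{sec:directed}. Player $i$ has terminals $s_i,t_i$ and chooses a simple path $A_i$ between them. In a profile $A=(A_1,\dots,A_n)$, the \emph{load} $n_e=n_e(A)$ is the number of paths that contain $e$. The cost of player $i$ and the cost of her best response are
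\[
\cost_i(A)=\sum_{e\in A_i}\frac{c_e}{n_e},\qquad \br_i(A)=\min_{Q}\ \cost_i(Q,A_{-i}).
\]
We write $c(X)$ for the total cost of an edge set $X$. The social cost is $SC(A)=\sum_i\cost_i(A)=c(\bigcup_iA_i)$. Its minimum $\opt$ is the cost of a cheapest \emph{Steiner forest}, that is, a forest that connects every pair $s_i,t_i$.

\begin{definition}
A profile $A$ is an $(\epsilon,\delta)$-equilibrium if
\[
\sum_{i}\max\{0,\ \cost_i(A)-(1+\epsilon)\,\br_i(A)\}\le\delta\cdot\opt .
\]
\end{definition}

The price of stability of $(\epsilon,\delta)$-equilibria is the least value of $SC(A)/\opt$ over these profiles. The \emph{total regret} of $A$ is $\sum_i(\cost_i(A)-\br_i(A))$.

A function $\psi$ on the nonnegative integers defines a potential
\[
\Psi(A)=\sum_{e\in E}c_e\,\psi(n_e).
\]
For an integer $\beta\ge2$, we call $\psi$ \emph{$\beta$-bounded} if it is concave and nondecreasing, $\psi(0)=0$, $\psi(1)=1$, and for all $j\ge1$ we have $\psi(j)-\psi(j-1)\le1/j$ and $\psi(j)\le\beta$. Such a function satisfies $\psi(b)-\psi(a)\le\ln(b/a)$ for $b\ge a\ge1$. Rosenthal's potential \cite{Ros} corresponds to $\psi(j)=H_{\min(j,n)}$, and its minimizers are exact equilibria.

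We use two facts about multigraphs. An edge set is a cut, meaning the set of edges leaving some vertex set, if and only if it meets every cycle in an even number of edges. The second fact is the theorem of Tutte and Nash-Williams \cite{Tut,NW}: a multigraph has $k$ edge-disjoint spanning trees if and only if every partition of its vertices into $p$ parts is crossed by at least $k(p-1)$ edges. In particular, $2k$-edge-connectivity suffices.

\section{Undirected Games -- Rerouting}

This section contains the two combinatorial lemmas. In the first, many requests are routed in a forest, and each request could instead use an extra edge of its own. We show that a small sample of the extra edges makes almost all of the forest lightly loaded.

\begin{lemma}\label{lem:forest}
Let $F$ be a forest and $D$ a finite family of \emph{requests}, each a pair of vertices in the same tree of $F$. Let $0<q\le1$ and let $J\ge0$ be an integer. There are a random subfamily $D'\subseteq D$ and a random routing of all requests, in the graph obtained from $F$ by adding an edge for each request of $D'$, such that
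\begin{enumerate}
\item[(a)] each request belongs to $D'$ with probability at most $q$;
\item[(b)] each edge of $F$ carries $300^{J+1}/q$ or more requests with probability at most $(4/5)^J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $F_0=F$ and $q_j=q/300^j$. In round $j=1,\dots,J$ we sample every request independently with probability $q_j$. In $F_{j-1}$ we identify the two vertices of each sampled request, which gives a multigraph $\Gamma$. We let $F_j$ be a spanning forest of $\Gamma$, chosen as described below. The family $D'$ consists of all sampled requests, so (a) holds. The paths in $F_J$ give the routing, since identified vertices are joined by edges of $D'$.

Let $L_j(e)$ be the number of requests whose path in $F_j$ contains $e$, which is zero if $e\notin F_j$. Let $x_j(e)=\min\{1,q_{j+1}L_j(e)\}$. We will show that, conditioned on the earlier rounds,
\begin{equation}\label{eq:decay}
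\E\,x_j(e)\le\tfrac45\,x_{j-1}(e).
\end{equation}
This gives $\Pr[L_J(e)\ge1/q_{J+1}]\le\E\,x_J(e)\le(4/5)^J$, which is (b).

Fix a round and write $p=q_j$. Unless stated otherwise, the path of a request means its path in $F_{j-1}$. An edge is \emph{hit} if it lies on the path of a sampled request. An edge that is not hit is a bridge of $\Gamma$ and separates the same requests as before, so its load does not change. An edge that is hit lies on a cycle of $\Gamma$.

\emph{Good edges.} If $e$ is hit, let $I(e)$ be the intersection of the paths of the sampled requests through $e$, and let $N(e)$ be the number of requests through $e$ whose path does not contain all of $I(e)$. If $e$ is not hit, let $N(e)=L_{j-1}(e)$.

Root each of the two trees on either side of $e$ at its endpoint of $e$. For each side, list the requests through $e$ in the depth-first order of their ends on that side. Every subtree corresponds to an interval of the list. So a request that lies between the first and the last sampled request in both lists has a path containing $I(e)$. In each list, the expected number of entries before the first sampled one is at most $1/p$, and the same holds after the last one. Hence $\E N(e)\le4/p$. Call $e$ \emph{good} if $N(e)\le16/p$. This has probability at least $3/4$.

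\emph{Choice of $F_j$.} Call two hit edges equivalent if every cycle of $\Gamma$ contains both or neither. Thus two distinct hit edges are equivalent exactly when they form a cut. From each class choose a representative, and choose a good edge if the class has one. Every cycle contains a representative, so the other edges of $\Gamma$ form a forest. Contract this forest. A cut of the result is a cut of $\Gamma$ made of representatives, so it cannot have one or two edges. Each component is therefore $3$-edge-connected or a single vertex. After doubling its edges it has three edge-disjoint spanning trees, and an original edge belongs to at most two of them. Choose one of the three at random in each component, and restore the contracted edges. The resulting spanning forest $F_j$ omits each representative with probability at least $1/3$.

\emph{The new loads.} Suppose that $e$ is hit and good, and that the representative $f$ of its class is omitted. If $f=e$, then $L_j(e)=0$. Otherwise $f$ is good and $\{e,f\}$ is a cut of $\Gamma$. A request uses $e$ in $F_j$ only if this cut separates it, that is, only if its old path contains exactly one of $e$ and $f$. The path of a sampled request is closed in $\Gamma$, so it contains both or neither. Hence $f\in I(e)$ and $e\in I(f)$, and $L_j(e)\le N(e)+N(f)\le32/p$. In both cases $x_j(e)\le32/300<1/9$.

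Now let $x=x_{j-1}(e)$. If $x<1$, then $e$ is always good, and it is hit with probability at most $x$. When it is not hit, $x_j(e)=x/300$. So
\[
\E\,x_j(e)\le\frac{x}{300}+x\Big(\frac23+\frac13\cdot\frac19\Big)\le\frac45\,x .
\]
Suppose that $x=1$. A good edge that is not hit has $x_j(e)\le16/300<1/9$. So $x_j(e)\le1/9$ with probability at least $\frac34\cdot\frac13$, and $\E\,x_j(e)\le\frac34+\frac1{36}\le\frac45$. This proves \eqref{eq:decay}.
\end{proof}

In the second lemma each player has two paths $P_i$ and $Q_i$, and $H$ is a set of edges that can absorb some extra load. We want the players to behave on $H$ as if they had moved to $Q_i$, while opening few of the other edges of these paths.

\begin{lemma}\label{lem:reroute}
Let $H\subseteq E$, and let $P_i$ and $Q_i$ be $s_i$--$t_i$ paths for every player $i$. Let $a_e$ be the number of these $2n$ paths that contain $e$. Let $k\ge1$ be an integer and $0<\eta\le1$. There are a random set $R\subseteq E\setminus H$ and a random profile $W$ such that
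\begin{enumerate}
\item[(a)] $W_i\subseteq H\cup R\cup P_i$ for every $i$;
\item[(b)] $\Pr[e\in R]\le2a_e/k$ for every $e\notin H$;
\item[(c)] for every $e\in H$, with probability at least $1-\eta$,
\[
n_e(W)\le|\{i:e\in Q_i\}|+k\,(2/\eta)^{50}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The \emph{tour} of player $i$ is $P_i$ followed by the reverse of $Q_i$. We first assign to each tour a connected vertex set, its \emph{home}, so that few tours use any edge of $H$ outside their homes. We then apply Lemma~\ref{lem:forest}.

\emph{Step 1: homes.} We maintain disjoint vertex sets, called clusters, each connected in $H\cup R$. Initially $R=\emptyset$ and the clusters are the components of $(V,H)$. Each tour is represented by a closed walk on the clusters. Its steps are called \emph{links}, and different steps are different links. Initially there is one link for each traversal of an edge between two clusters, and the link \emph{carries} that edge. We maintain that adding the edges carried by a link to $H\cup R$ connects the two clusters at its ends. Loops are discarded whenever they arise. When a closed walk has no links, it stays at a single cluster. This cluster, as it is at that moment, is the home of the tour.

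While there are links, perform one of the following operations.
\begin{itemize}
\item If some cluster has positive degree less than $2k$, \emph{remove} it. Wherever a closed walk enters and leaves this cluster, replace the two links by one link that carries the edges of both.
\item Otherwise, the $N$ clusters of positive degree span at least $kN$ links. Take a minimal set $X$ of two or more clusters that spans at least $k(|X|-1)$ links. By minimality, every partition of $X$ into $p$ parts is crossed by at least $k(p-1)$ links, so $X$ has $k$ edge-disjoint spanning trees. Choose one of them uniformly, add the edges carried by its links to $R$, and \emph{merge} the clusters of $X$.
\end{itemize}
Both operations preserve the invariants and reduce the number of clusters. A traversal of an edge is carried by at most one link at a time. If this link is spanned by a merged set, then it is chosen with probability at most $1/k$ and afterwards becomes a loop. So Step~1 puts $e$ in $R$ with probability at most $a_e/k$.

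The two ends of an edge $e\in H$ always lie in the same cluster, until that cluster is removed. The closed walk of a tour through $e$ keeps visiting this cluster until the cluster is removed or becomes the home of the tour. At the removal, each visiting tour accounts for at least two of its fewer than $2k$ links. Hence
\begin{equation}\label{eq:home}
\text{every $e\in H$ lies on fewer than $k$ tours whose home does not contain $e$.}
\end{equation}

\emph{Step 2: paths.} If $P_i$ avoids the home of tour $i$, set $W_i=P_i$. Otherwise let $u$ and $v$ be the first and last vertices of $P_i$ in the home. Let $Z_i$ be the walk that goes from $u$ back along $P_i$ to $s_i$, then along $Q_i$ to $t_i$, and then back along $P_i$ to $v$. Call an edge of $Z_i$ \emph{internal} if it belongs to $H$ and lies in the home. By the choice of $u$ and $v$, internal edges belong to $Q_i$. Deleting them splits $Z_i$ into subwalks, called \emph{detours}, with both ends in the home. An edge $e\notin H$ lies on at most $a_e$ detours. By \eqref{eq:home}, an edge of $H$ lies on fewer than $2k$ detours.

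Let $F$ be a spanning forest of $H\cup R$, and make the two ends of each detour a request. They lie in the same tree because homes are connected. Apply Lemma~\ref{lem:forest} with $q=\eta/(4k)$ and $J=\lceil\log_{5/4}(2/\eta)\rceil$. Call a detour \emph{selected} if its request is in $D'$, and add to $R$ the edges of selected detours that are not in $H$. This adds $e$ with probability at most $a_eq\le a_e/k$, so (b) holds.

Every request now has a route in $H\cup R$, in which each extra edge of Lemma~\ref{lem:forest} is replaced by its selected detour. Player $i$ follows $P_i$ to $u$, then $Z_i$ with each detour replaced by the route of its request, and then $P_i$ from $v$ to $t_i$. Let $W_i$ be a simple path contained in this walk. This gives (a).

Finally, fix $e\in H$. With probability at least $1-2kq=1-\eta/2$, it lies on no selected detour. With probability at least $1-\eta/2$, fewer than $300^{J+1}/q$ requests use it as an edge of $F$. When both events occur, $e$ is used only through these requests, by players with $e\in Q_i$, and by the players counted in \eqref{eq:home}. Since $\log_{5/4}300<26$, we have
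\[
k+300^{J+1}/q\le k+300^2(2/\eta)^{26}\cdot4k/\eta\le k\,(2/\eta)^{50},
\]
and (c) follows.
\end{proof}

\section{Undirected Games -- Cost}

A minimizer of a $\beta$-bounded potential clearly costs at most $\beta\cdot\opt$. Rerouting along an optimal forest reduces the factor to $O(\log\beta)$.

\begin{theorem}[Potential-Cost-Upper-Bound]\label{thm:cost}
Let $\psi$ be $\beta$-bounded, let $A$ minimize $\Psi$, and let $T$ be any Steiner forest. The set $Y$ of edges used by $A$ outside $T$ satisfies $c(Y)=O(\log\beta)\,c(T)$.
\end{theorem}

\begin{proof}
Comparing $A$ with the profile that uses only $T$ gives $c(Y)\le\Psi(A)\le\beta\,c(T)$.

Fix an integer $1\le t\le n+1$. Apply Lemma~\ref{lem:reroute} with $H=T\cup\{e:n_e\ge t\}$, with $P_i$ the path of player $i$ in $T$, and with $Q_i=A_i$, $k=4\beta t$ and $\eta=\beta^{-2}$. The extra load in (c) is $Kt$, where $K=4\beta(2\beta^2)^{50}$.

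An edge $e\notin H$ has $a_e=n_e<t$, and $W$ uses it only if $e\in R$. So $\E\,\psi(n_e(W))\le2\beta n_e/k\le\psi(n_e)/2$. For $e\in H$, the expected increase of $\psi$ is at most $\psi(n_e+Kt)-\psi(n_e)+1/\beta$. This is at most $\psi(t)+\ln K+1$ for every edge, and at most $\ln(1+Kt/n_e)+1/\beta$ if $n_e\ge1$. We use the first bound on $T$ and the second on $Y$. From $\Psi(A)\le\E\,\Psi(W)$ and $c(Y)/\beta\le c(T)$ we get
\begin{equation}\label{eq:light}
\frac12\sum_{e\in Y:\ n_e<t}c_e\,\psi(n_e)\ \le\ (\psi(t)+\ln K+2)\,c(T)+\sum_{e\in Y:\ n_e\ge t}c_e\ln\Big(1+\frac{Kt}{n_e}\Big).
\end{equation}

Let $\lambda=8\ln(1+K)=O(\log\beta)$. For $j\ge0$, let $t_j$ be the least $t\le n$ with $\psi(t)\ge2^j\lambda$, or $n+1$ if there is none. Then $\psi(t_j)\le2^j\lambda+1$. Let $y_0$ be the cost of the edges of $Y$ with $n_e<t_0$. For $j\ge1$, let $y_j$ be the cost of those with $t_{j-1}\le n_e<t_j$.

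Consider \eqref{eq:light} for $t=t_j$. An edge with $n_e\ge t_{j+1}$ has $\ln(n_e/t_j)\ge\psi(n_e)-\psi(t_j)\ge\lambda-1\ge\ln(K\beta)$. So these edges contribute at most $c(Y)/\beta\le c(T)$ to the last sum. The other edges in that sum contribute at most $\lambda y_{j+1}/8$. The right side is therefore at most
\[
(2^j\lambda+\ln K+4)\,c(T)+\lambda y_{j+1}/8\ \le\ 2^{j+1}\lambda\,c(T)+\lambda y_{j+1}/8 .
\]
For $j\ge1$ the left side is at least $2^{j-2}\lambda y_j$, so $y_j\le8c(T)+y_{j+1}/4$. Since $y_j=0$ for $j>\log_2\beta$, downward induction gives $y_j\le11c(T)$ for all $j\ge1$. For $j=0$ the left side is at least $y_0/2$, so $y_0\le7\lambda\,c(T)$. Summing over $j$ proves the theorem.
\end{proof}

\section{Undirected Games -- Regret}

We now choose the potential. Let $1/\gamma\ge2$ be an integer, and put
\[
g(j)=j^{-1-\gamma},\qquad\psi(m)=\sum_{j=1}^mg(j).
\]
We call the resulting $\Psi$ the \emph{$\gamma$-potential}. Comparison with an integral gives
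\begin{equation}\label{eq:tail}
\psi(x)-\psi(m)\le\frac2\gamma\,(m+1)^{-\gamma}\qquad\text{for all }x,m\ge0,
\end{equation}
so $\psi$ is $(2/\gamma)$-bounded. We start with two elementary estimates.

\begin{lemma}\label{lem:arith}
For all integers $m\ge1$ and $m',M,x\ge0$,
\begin{align*}
\psi(m'+M)-\psi(m)&\le(m'-m)\,g(m+1)+3m^{-\gamma}\ln(1+M/m),\\
\psi(x)-\psi(m)&\le(m'-m)\,g(m+1)+3m^{-\gamma}/\gamma .
\end{align*}
\end{lemma}

\begin{proof}
Note that $m\,g(m+1)\le m^{-\gamma}$. If $M\le m$, concavity bounds the left side of the first inequality by $(m'+M-m)\,g(m+1)$, and $M/m\le2\ln(1+M/m)$. If $M>m$, that side is at most
\[
\psi(m+M)-\psi(m)+m'g(m+1)\le m^{-\gamma}\ln(1+M/m)+(m'-m)\,g(m+1)+m^{-\gamma},
\]
and $1\le2\ln(1+M/m)$. The second inequality follows from \eqref{eq:tail} and $(m'-m)\,g(m+1)\ge-m^{-\gamma}$.
\end{proof}

The $\gamma$-potential understates the price of an edge of load $m$ by the factor $m^\gamma$, which is unbounded. The next theorem shows that this does little harm in total. In its proof, Lemma~\ref{lem:reroute} is applied to the players' best responses, and the crowded edges of the profile itself absorb the extra load.

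\begin{theorem}[Potential-Regret-Upper-Bound]\label{thm:regret}
Every minimizer $A$ of the $\gamma$-potential has total regret $O(\gamma\log^2(1/\gamma))\,SC(A)$.
\end{theorem}

\begin{proof}
Let $Q_i$ be a best response of player $i$. Let $o_e$ be the number of players with $e\in A_i\setminus Q_i$, and $u_e$ the number with $e\in Q_i\setminus A_i$. Terms with $o_e=0$ are read as zero. The total regret is
\[
\rho=\sum_ec_e\Big(\frac{o_e}{n_e}-\frac{u_e}{n_e+1}\Big).
\]
No single player lowers $\Psi$ by moving to $Q_i$. Summing these $n$ inequalities gives
\begin{equation}\label{eq:single}
\sum_ec_e\big(o_e\,g(n_e)-u_e\,g(n_e+1)\big)\le0 .
\end{equation}
We subtract the left side of \eqref{eq:single} from $\rho$, and use $1/m-g(m)=(m^\gamma-1)g(m)$ and $(n_e+1)^\gamma\ge n_e^\gamma$. Edges of load at most one contribute nothing positive, so
\[
\rho\le\sum_{e:\ n_e\ge2}c_e\,(n_e^\gamma-1)\big(o_e\,g(n_e)-u_e\,g(n_e+1)\big).
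\]
Replacing $g(n_e)$ by $g(n_e+1)$ changes this by at most $\gamma\,SC(A)$, because $o_e\le n_e$ and
\[
(m^\gamma-1)\,m\,\big(g(m)-g(m+1)\big)\le(1+\gamma)\frac{1-m^{-\gamma}}{m}\le(1+\gamma)\,\gamma\,\frac{\ln m}{m}\le\gamma .
\]
For $2\le t\le n$, define
\[
H_t=\{e:n_e\ge t\},\qquad d_t=t^\gamma-(t-1)^\gamma,\qquad\Delta_t=\sum_{e\in H_t}c_e\,(o_e-u_e)\,g(n_e+1).
\]
Since $\sum_{t=2}^md_t=m^\gamma-1$, we have shown that
\begin{equation}\label{eq:layers}
\rho\le\gamma\,SC(A)+\sum_{t=2}^nd_t\Delta_t .
\end{equation}

To bound $\Delta_t$, apply Lemma~\ref{lem:reroute} with $H=H_t$, $P_i=A_i$, the best responses $Q_i$, $k=t/\gamma$ and $\eta=\gamma^2$. The extra load in (c) is $Kt$, where now $K=\gamma^{-1}(2/\gamma^2)^{50}$. An edge $e\in H_t$ lies on $n_e-o_e+u_e$ of the paths $Q_i$. We use the first inequality of Lemma~\ref{lem:arith} when the bound in (c) holds, and the second when it fails. This gives
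\[
\E\,\psi(n_e(W))-\psi(n_e)\le(u_e-o_e)\,g(n_e+1)+3n_e^{-\gamma}\big(\ln(1+Kt/n_e)+\gamma\big).
\]
By (a), the load of an edge $e\notin H_t$ can increase only if $e\in R$. By (b) and \eqref{eq:tail}, the expected increase of $\psi$ on such an edge is at most $4a_e(n_e+1)^{-\gamma}/t$. So $\Psi(A)\le\E\,\Psi(W)$ implies
\begin{equation}\label{eq:delta}
\Delta_t\le\sum_{e\in H_t}3c_e\,n_e^{-\gamma}\big(\ln(1+Kt/n_e)+\gamma\big)+\sum_{e\notin H_t}\frac{4c_e\,a_e\,(n_e+1)^{-\gamma}}{t}.
\end{equation}

We multiply \eqref{eq:delta} by $d_t$ and sum over $t$, using $d_t\le2\gamma t^{\gamma-1}$. Fix an edge $e$ and let $m=n_e$. The values $t\le m$ occur only for used edges, and they contribute at most $c_e$ times
\[
3\gamma+6\gamma\sum_{t=1}^m\frac{\ln(1+Kt/m)}{t}\ \le\ 3\gamma+6\gamma\big(1+(1+\ln K)\ln(1+K)\big)=O(\gamma\log^2(1/\gamma)).
\]
Here the terms with $t\le m/K$ are each at most $K/m$, and the remaining values of $1/t$ add up to at most $1+\ln K$. The values $t>m$ contribute at most $c_e$ times
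\[
8\gamma\,a_e\,(m+1)^{-\gamma}\sum_{t\ge m+1}t^{\gamma-2}\ \le\ \frac{24\gamma\,a_e}{m+1}.
\]
Finally, $a_e\le2n_e+u_e$, and $\rho\ge0$ gives $\sum_ec_eu_e/(n_e+1)\le\sum_ec_eo_e/n_e\le SC(A)$. Hence $\sum_ec_ea_e/(n_e+1)\le3\,SC(A)$. Substituting these bounds in \eqref{eq:layers} completes the proof.
\end{proof}

\section{Undirected Games -- PoS}\label{sec:pos}

We now combine the two theorems. To take advantage of $\epsilon$, we make the edges outside an optimal forest look more expensive.

\begin{theorem}[Undirected-PoS-Upper-Bound]\label{thm:main}
For every $\epsilon\ge0$ and $0<\delta\le1/2$, every undirected network design game has an $(\epsilon,\delta)$-equilibrium of cost at most
\[
\Big(1+\frac{O(\log(1/\delta))}{1+\epsilon}\Big)\opt .
\]
The hidden constant is absolute.
\end{theorem}

\begin{proof}
Let $T$ be an optimal Steiner forest. In the \emph{scaled game}, whose quantities we mark by primes, the cost of every edge outside $T$ is multiplied by $1+\epsilon$. In every profile, $\cost_i\le\cost_i'$ and $\br_i'\le(1+\epsilon)\,\br_i$. So
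\begin{equation}\label{eq:scaled}
\max\{0,\ \cost_i-(1+\epsilon)\,\br_i\}\le\cost_i'-\br_i'.
\end{equation}

Let $A$ minimize the $\gamma$-potential of the scaled game. Theorem~\ref{thm:cost} with $\beta=2/\gamma$ gives $(1+\epsilon)\,c(Y)=O(\log(1/\gamma))\,\opt$. Therefore
\[
SC(A)\le\Big(1+\frac{O(\log(1/\gamma))}{1+\epsilon}\Big)\opt\qquad\text{and}\qquad SC'(A)=O(\log(1/\gamma))\,\opt .
\]
By Theorem~\ref{thm:regret}, the total regret of $A$ in the scaled game is $O(\gamma\log^3(1/\gamma))\,\opt$. Take $1/\gamma=\lceil C/\delta^2\rceil$ for a large enough absolute constant $C$. Then this regret is at most $\delta\cdot\opt$, and $\log(1/\gamma)=O(\log(1/\delta))$. By \eqref{eq:scaled}, $A$ is an $(\epsilon,\delta)$-equilibrium.
\end{proof}

The case $\epsilon=0$ has two direct consequences.

\begin{corollary}
Let $0<\delta\le1/2$ and $0<\theta\le1$. Every undirected network design game has
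\begin{enumerate}
\item[(a)] a profile of cost $O(\log(1/\delta))\,\opt$ that becomes an exact equilibrium when the players are offered payments, totalling at most $\delta\cdot\opt$, for keeping their paths;
\item[(b)] a profile of cost $O(\log(1/(\theta\delta)))\,\opt$ in which the players with $\cost_i>(1+\theta)\,\br_i$ together pay at most $\delta\cdot\opt$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), take a $(0,\delta)$-equilibrium and offer each player her regret. For (b), take a $(0,\theta\delta/2)$-equilibrium. A player with $\cost_i>(1+\theta)\,\br_i$ has regret at least $\theta\,\cost_i/2$.
\end{proof}

Our proofs compare the minimizer with only $O(n)$ explicit random profiles. This turns them into a local search algorithm.

\begin{theorem}[Undirected-PoS-Algorithm]\label{thm:alg}
There is a randomized algorithm that, given an undirected game, $\epsilon\ge0$ and $0<\delta\le1/2$, returns an $(\epsilon,\delta)$-equilibrium of cost at most $\big(2+O(\log(1/\delta))/(1+\epsilon)\big)\opt$. Its expected running time is polynomial in the input size and $1/\delta$.
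\end{theorem}

\begin{proof}
Compute a Steiner forest $T$ with $c(T)\le2\,\opt$ \cite{AKR}. We may assume that $c(T)>0$. Form the scaled game for this forest, choose $\gamma$ as before with a larger $C$, and let $\xi=\gamma\,c(T)/n$. Start from the profile that uses only $T$. The algorithm never increases $\Psi$, so $\Psi(A)\le2c(T)/\gamma$ throughout.

Apart from this bound, Theorems~\ref{thm:cost} and~\ref{thm:regret} use minimality only in the form $\Psi(A)\le\E\,\Psi(W)$. Here $W$ is one of the $n$ single best responses, or one of the $O(n)$ random profiles behind \eqref{eq:light} and \eqref{eq:delta}. Each can be sampled in polynomial time. The tree packings, and a set of clusters in Lemma~\ref{lem:reroute} that has $k$ edge-disjoint spanning trees, are found by matroid partition \cite{Edm}.

Suppose that all these comparisons hold up to an additive $\xi$. Then the right side of \eqref{eq:light} grows by $\xi\le c(T)$, which the subsequent estimates absorb. The bound on $\rho$ grows by at most $n\xi+\xi\sum_td_t\le2\gamma\,c(T)$. So, in the scaled game, $A$ has $c'(Y)=O(\log(1/\gamma))\,c(T)$ and total regret $O(\gamma\log^3(1/\gamma))\,c(T)$. These two bounds imply the theorem as before. They can be checked directly, and the algorithm stops when they hold.

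Otherwise, some comparison has $\E\,\Psi(W)<\Psi(A)-\xi$. Since $\Psi(W)\ge0$, a sample of $W$ lowers $\Psi$ by $\xi/2$ with probability at least $\xi/(2\Psi(A))\ge\gamma^2/(4n)$. The algorithm samples all the comparison profiles repeatedly, evaluates $\Psi$ to within $\xi/16$, and moves to a sample whose computed potential is lower by $\xi/4$. Each move lowers $\Psi$ by at least $\xi/8$, so there are $O(n/\gamma^2)$ moves.
\end{proof}

For $\delta=0$, Theorem~\ref{thm:cost} alone gives a bound, which does depend on $n$.

\begin{corollary}
For $n\ge3$ and every $\epsilon\ge0$, every undirected network design game has an $\epsilon$-Nash equilibrium of cost at most $\big(1+O(\log\log n)/(1+\epsilon)\big)\opt$.
\end{corollary}

\begin{proof}
Minimize Rosenthal's potential in the scaled game of Theorem~\ref{thm:main}. The minimizer is an exact equilibrium of that game, so by \eqref{eq:scaled} it is an $\epsilon$-Nash equilibrium of the original one. Apply Theorem~\ref{thm:cost} with $\beta=\lceil H_n\rceil$.
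\end{proof}

\section{Directed Games -- PoS}\label{sec:directed}

We finish by checking that Theorem~\ref{thm:main} is a property of undirected graphs, and not a consequence of the relaxed definition alone. The instance is that of \cite{ADK}, with a more expensive shared arc.

\begin{theorem}[Directed-PoS-Lower-Bound]
For every $n$, $\epsilon\ge0$ and $\delta<1/4$, there is a directed game with $n$ players in which every $(\epsilon,\delta)$-equilibrium costs at least $\frac{H_n}{4(1+\epsilon)}\,\opt$.
\end{theorem}

\begin{proof}
All players have the same sink $t$. Player $j$ has a private arc $(s_j,t)$ of cost $1/j$ and an arc $(s_j,v)$ of cost zero. The shared arc $(v,t)$ costs $4(1+\epsilon)$, so $\opt\le4(1+\epsilon)$.

Suppose that $x\ge1$ players use the shared arc. Each of them pays $4(1+\epsilon)/x$. At least $x/2$ of them have index $j\ge x/2$, and hence $\br_j\le2/x$. Each of these players exceeds $(1+\epsilon)\,\br_j$ by at least $2(1+\epsilon)/x$. The total excess is then at least $1+\epsilon\ge\opt/4$. So in an $(\epsilon,\delta)$-equilibrium every player uses her private arc, and the social cost is $H_n$.
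\end{proof}

\end{document}
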